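# A converse to Rouquier's formula, and faithfulness of the 2-braid group for every Coxeter system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rouquier's formula computes the morphisms from the Rouquier complex of a positive lift to that of a negative lift. We prove that its vanishing statement characterises positive lifts among all braids, and that a one-sided version characterises the positive monoid. This holds for every Coxeter system of finite rank and every realization, in any characteristic. Rouquier's faithfulness conjecture follows in the same generality.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite. Let $\mathrm{Br}$ be its Artin–Tits group, with generators $\sigma_s$, positive monoid $\mathrm{Br}^+$ and standard parabolic subgroups $\mathrm{Br}_I$. Write $\mathbf w$ for the positive lift of $w\in W$.

Fix a realization (see §2). In its Hecke category, whose unit is $R$, consider
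$$F_s=[B_s\to R(1)],\qquad F_s^{-1}=[R(-1)\to B_s],$$
with $B_s$ in degree $0$. Their products are the Rouquier complexes $F_\beta$, for $\beta\in\mathrm{Br}$. Put $\Delta_w=F_{\mathbf w}$ and $\nabla_w=(\Delta_{w^{-1}})^{-1}$. In the homotopy category, put
$$E^{i,j}(X,Y)=\operatorname{Hom}(X,Y(j)[i]),\qquad E=\bigoplus_{i,j}E^{i,j}.$$

### Previous results

*Rouquier's formula* says that $E(\Delta_x,\nabla_y)$ is $R$, in cohomological degree $0$, if $x=y$, and is zero otherwise. It was conjectured by Rouquier and proved by Libedinsky–Williamson [LW] and Makisumi [Mak]; see also [ARV]. Maltoni [Mal] gave diagrammatic proofs of this formula and of the braid relations for the $F_s$.

Rouquier [Ro] conjectured that $F_\beta$ determines $\beta$. This was proved in type $A$ by Khovanov–Seidel [KS], in types $ADE$ by Brav–Thomas [BT], and for all finite $W$ by Jensen [Je]. Related actions on zigzag algebras were shown to be faithful in affine type $A$ [GTW] and for free groups [Li].

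The strongest related results are in two 2026 preprints of OpenAI [O1, O2]. For each Coxeter matrix they construct a framed zigzag algebra over $\mathbb C$ with a categorical action of $\mathrm{Br}$. In [O2], the stabiliser of the framing projectives is shown to be a prescribed standard parabolic subgroup. That theorem is not about Hecke categories. For these one must also handle modular, non-symmetric and non-faithful realizations, where Soergel's conjecture can be false or unknown.

### New results

**Theorem A.** Take any $(W,S)$, any realization and any $\beta\in\mathrm{Br}$.

1. Let $I\subset S$ and $w\in W$. Then $E(F_\beta,\nabla_y)=0$ for all $y\notin W_Iw$ if and only if $\beta\in\mathrm{Br}_I\,\mathbf w$.
2. We have $E^{i,j}(\Delta_x,F_\beta\nabla_y)=0$ for all $x,y\in W$ and all $i+j<0$ if and only if $\beta\in\mathrm{Br}^+$. It suffices to test $x\in S$.

For $I=\varnothing$, part 1 says that $\mathbf w$ is the only braid with the vanishing property in Rouquier's formula.

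**Corollary B (Rouquier's conjecture).** For any $(W,S)$ and any realization, if $F_\alpha$ and $F_\beta$ are homotopy equivalent, then $\alpha=\beta$. It is enough that they be equivalent up to shift, or after forgetting the internal grading.

The case of non-faithful realizations has a group-theoretic consequence.

**Corollary C.** Obtain $\mathrm{Br}'$ from $\mathrm{Br}$ by replacing some finite labels $m_{st}$ by $\infty$, and let $m$ be the least label replaced. The shortest nontrivial element of the kernel of $\mathrm{Br}'\to\mathrm{Br}$ has word length exactly $2m$.

To my knowledge these statements are new in this generality.

### Method and credit

Section 3 proves a detection theorem for abstract braid actions. Its strategy is that of [O1, O2]: harmonic heights on spherical cosets, convex hulls of subobjects, and a comparison of two critical cosets. The version here is axiomatic, uses only top cohomology, and detects positivity without a frame. No result of [O1, O2] is assumed. Testing divisibility by extreme cohomology goes back to [BT, Je], and the polytopes resemble those of [BKT].

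Section 4 builds such an action from a quotient of the Hecke category. As in [Je], the quotient comes from the elements with a unique reduced word. A supertrace argument and a comparison with the universal Coxeter group replace Soergel's conjecture. Section 5 reaches all realizations by deformation.

## 2. The Hecke category

A *realization* consists of a noetherian domain $\Bbbk$, a free $\Bbbk$-module $V$ of finite rank, and elements $\alpha_s\in V$, $\alpha_s^\vee\in V^\ast$. These are surjective as linear forms, $\alpha_s^\vee(\alpha_s)=2$, and $W$ acts by $s(v)=v-\alpha_s^\vee(v)\alpha_s$. With $a_{st}=\alpha_s^\vee(\alpha_t)$, we require
$$a_{st}=a_{ts}=0\ \text{ if } m_{st}=2,\qquad \Psi_{m_{st}}(a_{st}a_{ts})=0\ \text{ if } 3\le m_{st}<\infty. \tag{2.1}$$
Here $\Psi_m$ is the minimal polynomial of $4\cos^2(\pi/m)$. This restates the usual vanishing of two-coloured quantum binomial coefficients [Ab2, Assumption 1.1], [Ha]. Indeed, for $m\ge3$ and $a_{st}a_{ts}=z+2+z^{-1}$, both conditions say that $z$ is a root of the $m$-th cyclotomic polynomial.

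Let $R=\operatorname{Sym}V$, with $V$ in degree $2$, and let $Q$ be its fraction field. We use Abe's model $\mathcal H$ of the Hecke category [Ab1]. An object is a graded $R$-bimodule $M$ with a decomposition $M\otimes_RQ=\bigoplus_{x\in W}M^x_Q$, where $mf=x(f)m$ on $M_Q^x$. Morphisms preserve the decomposition. The category $\mathcal H$ is generated by the $B_s=R\otimes_{R^s}R(1)$ under products, sums, shifts and summands.

If $W$ acts faithfully on $V$, then $\mathcal H$ is the ordinary category of Soergel bimodules. It is equivalent to the diagrammatic category of [EW, Mal] when the latter is defined [Ab1, Theorem 5.6], [Ab2]. We use two results from [Ab1, §§3–5], which apply by [Ab2, Theorem 1.2].

**(H1)** For any choice of light leaves, the double leaves form a left $R$-basis of the graded Hom space between Bott–Samelson objects $B_{\underline x}$ and $B_{\underline y}$. They are built from dots, trivalent vertices and braid morphisms. The last are degree-zero maps $B_{sts\cdots}\to B_{tst\cdots}$ preserving $1\otimes\dots\otimes1$. If $\underline x$ is a reduced word for $x$, let $N_{\underline x}(\underline y)$ be the quotient by maps factoring through words shorter than $\underline x$. It is free on the upside-down light leaves of $\underline y$ with value $x$.

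**(H2)** Over a field, $\mathcal H$ is Krull–Schmidt and categorifies the Hecke algebra. Graded ranks of Hom spaces are given by the standard form on that algebra.

Let $\mathcal K$ be the bounded homotopy category of sums of shifted Bott–Samelson objects. Let $\mathcal K_{<n}$ be the triangulated subcategory generated by those of length $<n$. With $\langle1\rangle=(1)[-1]$, there are triangles
$$R\langle1\rangle\to F_s\to B_s\to,\qquad B_s\to F_s^{-1}\to R\langle-1\rangle\to. \tag{2.2}$$
The complexes $F_s$ and $F_s^{-1}$ are inverse by a rank-one computation [Ro, Mal]. We recall the remaining basic facts with a proof, a variant of Maltoni's cancellation argument, since we allow unbalanced realizations.

**Lemma 2.1.** The $F_s$ satisfy the braid relations, $E(\Delta_x,\mathcal K_{<\ell(x)})=0$, and Rouquier's formula holds.

*Proof.* Let $\underline x$ be reduced. We claim that $E(F_{\underline x},B_{\underline y})$ lies in cohomological degree $0$, and that its natural surjection onto $N_{\underline x}(\underline y)$ is bijective. This is clear for the empty word.

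Suppose it holds for $\underline x$, and $xs>x$. Then $E(F_{\underline x}F_s,B_{\underline y})=E(F_{\underline x},B_{\underline y}F_s^{-1})$ is the cohomology of
$$N_{\underline x}(\underline y)(-1)\to N_{\underline x}(\underline ys).$$
This map appends $U0$ to each light leaf. It is therefore injective, with free cokernel of the same rank as $N_{\underline xs}(\underline y)$. A surjection between free modules of equal finite rank is bijective, so the claim follows. In particular $E(F_{\underline x},\mathcal K_{<\ell(x)})=0$.

Let $m=m_{st}<\infty$. The two braid morphisms are inverse modulo shorter words. So the two alternating products of $m$ factors $F_s,F_t$ are isomorphic in $\mathcal K/\mathcal K_{<m}$. Both are left orthogonal to $\mathcal K_{<m}$, so they are isomorphic in $\mathcal K$.

Rouquier's formula for $y=1$ is now proved. If $y=y's>y'$, then $E(\Delta_x,\nabla_y)=E(\Delta_xF_s,\nabla_{y'})$. When $xs>x$, this vanishes by induction. When $xs<x$, we have $x\ne y'$, so (2.2) and induction identify it with $E(\Delta_{xs},\nabla_{y'})$. ∎

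**Lemma 2.2.** Suppose $\Bbbk$ is a field. Each $Z\in\mathcal K$ is an iterated extension of objects $\Delta_x(j)[i]$ with $E(Z,\nabla_x)\neq0$. If $E^{i,j}(Z,\nabla_x)=0$ for all $x$ and all $i+j<0$, only terms with $i+j\ge0$ are needed.

*Proof.* By (2.2), the $\Delta_x(j)$ generate $\mathcal K$. There is a map $\Delta_y\to\nabla_y$ with cone in $\mathcal K_{<\ell(y)}$. Hence $E(\Delta_x,\Delta_y)=E(\Delta_x,\nabla_y)$ when $\ell(x)\ge\ell(y)$.

The subcategories generated by the shifts of the individual $\Delta_x$ are thus semiorthogonal. So $Z$ is an iterated extension of finitely many objects $Y_x\Delta_x$, at most one for each $x$. Here $Y_x$ is a bounded minimal complex of finite graded free $R$-modules. Lemma 2.1 gives $E(Z,\nabla_x)=E(Y_x,R)$.

The differential of $Y_x$ strictly increases $i+j$ on its terms $R(j)[i]$. If $Y_x\neq0$, projection onto a term with least $i+j$ is therefore a chain map. By minimality it is not null-homotopic. Both statements follow. ∎

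**The "if" parts of Theorem A.** By (2.2), the triangulated category generated by the $\Delta_v(j)$ with $v\in W_Iw$ is stable under left multiplication by $F_s^{\pm1}$ for $s\in I$. Rouquier's formula then gives the implication in part 1.

Let $\mathcal N$ be the extension closure of the $\nabla_y(j)[i]$ with $i+j\le0$. If $sy<y$, then $F_s\nabla_y=\nabla_{sy}$. Otherwise $F_s\nabla_y$ is an iterated extension of $\nabla_y\langle1\rangle$, $\nabla_y(-1)$ and $\nabla_{sy}$. So $F_s\mathcal N\subset\mathcal N$, and Rouquier's formula gives the implication in part 2. ∎

## 3. A detection theorem

### 3.1. Statement

Fix $I\subset S$ and put $\hat S=S\sqcup\{\ast\}$. For $s\ne t$, set $c_{st}=2\cos(\pi/m_{st})$, which is $2$ if $m_{st}=\infty$. Set $c_{s\ast}=0$ for $s\in I$, and $c_{s\ast}=1$ otherwise.

Give $\mathbb R^{\hat S}$ the symmetric form with $(e_a,e_a)=2$ and $(e_s,e_a)=-c_{sa}$ for $a\ne s$. Then $W$ acts by $s(v)=v-(v,e_s)e_s$. Inequalities between vectors are coordinatewise.

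Let $\mathcal D$ be a triangulated category with a bounded t-structure whose heart $\mathcal A$ has finite length. Suppose each simple object $L$ has a *colour* $a\in\hat S$ and a *weight* $\lambda(L)\ge1$. We assume that the weights take only finitely many values below any bound.

Define $d:K_0(\mathcal D)\to\mathbb R^{\hat S}$ by $d(L)=\lambda(L)e_a$. Let $\mathcal A_J$ be the Serre subcategory generated by the simples with colour in $J$.

A *reflection action* is a family of exact autoequivalences $T_s$ that satisfy the braid relations up to isomorphism, together with the following conditions.

- **(R1)** The functor $T_s[-1]$ permutes the simples of colour $s$. For every other simple $L$, we have $T_sL\in\mathcal A$.
- **(R2)** $d(T_sY)=s\,d(Y)$.
- **(R3)** There is a morphism of exact functors $\eta_s:T_s\to\mathrm{id}$ whose cones have all their cohomology in $\mathcal A_s$.

**Theorem 3.1.** Given a reflection action, let $0\ne X\in\mathcal A$ and $g\in\mathrm{Br}$ satisfy $T_gX\in\mathcal D^{\le0}$.

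(a) If $X$ has a simple quotient of each colour $s\in S$, then $g\in\mathrm{Br}^+$.

(b) If $X$ and $H^0(T_gX)$ lie in $\mathcal A_\ast$, then $g\in\mathrm{Br}_I$.

Call $J\subset S$ *spherical* if $W_J$ is finite, and let $w_J$ be its longest element. We use three classical facts. The subgroup $\mathrm{Br}_J$ is the Artin–Tits group of $W_J$ [vdL]. Artin monoids embed in their groups [Pa]. For spherical $J$, the order
$$g\preceq g'\iff g'g^{-1}\in\mathrm{Br}_J^+$$
makes $\mathrm{Br}_J$ a lattice [BS]. *Prefix* and *suffix* mean left and right divisor in the positive monoid.

### 3.2. Consequences of the axioms

By (R3),
$$H^i(T_gY)\cong H^i(Y)\ \text{ in }\mathcal A/\mathcal A_J\qquad(g\in\mathrm{Br}_J). \tag{3.1}$$
For positive $p$, the functor $T_p$ is right t-exact and $T_p^{-1}$ is left t-exact. So $\theta_p=H^0T_p$ is right exact on $\mathcal A$, and $H^0(T_pY)=\theta_pH^0(Y)$ for $Y\in\mathcal D^{\le0}$. In particular $\theta_{pq}=\theta_p\theta_q$. We write $T_w,\theta_w$ for $T_{\mathbf w},\theta_{\mathbf w}$.

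**Lemma 3.2.** Let $w\in W$ and $M\in\mathcal A$, and let $L$ be simple of colour $a$.

(a) We have $T_wM\in\mathcal D^{[-1,0]}$, and hence $d(\theta_wM)\ge w\,d(M)$. There is a subobject $K_w\subset M$ with $T_wK_w\in\mathcal A[1]$ and $T_w(M/K_w)\cong\theta_wM$. If $w\in W_J$, then $K_w\in\mathcal A_J$.

(b) If $a$ is a right descent of $w$, then $T_wL\in\mathcal A[1]$; otherwise $T_wL\in\mathcal A$. If $a$ is a left descent of $w$, then $T_w^{-1}L\in\mathcal A[-1]$; otherwise $T_w^{-1}L\in\mathcal A$. The colour $\ast$ is never a descent.

*Proof.* Suppose an exact autoequivalence $G$ sends $\mathcal A$ into $\mathcal D^{[-1,0]}$. By adjunction, so does $G^{-1}[1]$. Applying $G^{-1}$ to the truncation triangle of $GM$ gives a triangle $K\to M\to N\to$, with $K\in\mathcal D^{[-1,0]}$ and $N\in\mathcal D^{[0,1]}$. The long exact sequence forces $K,N\in\mathcal A$. In particular, $G$ sends each simple into $\mathcal A$ or $\mathcal A[1]$.

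Apply this to $T_w$ and $T_w^{-1}[1]$. Using (3.1), (R2) and the signs of roots, the first assertion of (a) implies all the other assertions for $w$.

We prove that first assertion by induction on length. Suppose $sw>w$. Then $T_sT_wM\in\mathcal D^{[-2,0]}$, and its $H^{-2}$ lies in $\mathcal A_s$. If this $H^{-2}$ is nonzero, (R1) gives a nonzero map $T_w^{-1}L'[1]\to M$, with $L'$ simple of colour $s$. This is impossible because $T_w^{-1}L'\in\mathcal A$. ∎

**Lemma 3.3.** Let $J$ be spherical and $Y\in\mathcal D^{\le0}$. Then $T_{w_J}^{-1}Y\in\mathcal D^{\le0}$ if and only if $H^0Y$ has no simple quotient with colour in $J$. Dually, for $Y\in\mathcal D^{\ge0}$, we have $T_{w_J}Y\in\mathcal D^{\ge0}$ if and only if $H^0Y$ has no simple subobject with colour in $J$.

*Proof.* By Lemma 3.2(b) and (3.1), $T_{w_J}[-1]$ is an autoequivalence of $\mathcal A_J$. Also $T_{w_J}^{\pm1}$ sends the other simples into $\mathcal A$. The condition $T_{w_J}^{-1}Y\in\mathcal D^{\le0}$ means that $\operatorname{Hom}(Y,T_{w_J}L[k])=0$ for all simple $L$ and all $k<0$. Only $k=-1$ and $L\in\mathcal A_J$ impose a condition, and it is the stated one. The second assertion is dual. ∎

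In particular, $\theta_sM$ has no simple quotient of colour $s$.

**Lemma 3.4.** Let $J$ be spherical and $Y\in\mathcal D$. The set $\{g\in\mathrm{Br}_J:T_gY\in\mathcal D^{\le0}\}$ is closed under meets. The set $\{g\in\mathrm{Br}_J:T_gY\in\mathcal D^{\ge0}\}$ is closed under joins.

*Proof.* The first set, say $U$, is an upper set. By Lemma 3.3 for $\{s,t\}$, if it contains $\sigma_s^{-1}z$ and $\sigma_t^{-1}z$, then it contains their meet.

Let $x,y\in U$ have a common upper bound $z$. We induct on the length of $z(x\wedge y)^{-1}$, and may assume $z\ne x,y$. Choose $z_1=\sigma_s^{-1}z\succeq x$ and $z_2=\sigma_t^{-1}z\succeq y$. Then $z_3=z_1\wedge z_2\in U$. Induction with upper bound $z_1$ gives $x\wedge z_3\in U$. Induction with upper bound $z_2$ gives $x\wedge y=(x\wedge z_3)\wedge y\in U$. The second assertion is dual. ∎

Let $q\in\mathrm{Br}_J^+$, and let $L$ be simple of colour $t\in J$. Taking the join of $q^{-1}$ and $\sigma_t^{-1}$, or the meet of $q$ and $\sigma_t$, gives
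$$\begin{aligned}T_q^{-1}L\in\mathcal D^{\ge1}&\iff\sigma_t\text{ is a prefix of }q,\\ \theta_qL=0&\iff\sigma_t\text{ is a suffix of }q.\end{aligned} \tag{3.2}$$

For $r\in S$, call $N\in\mathcal A$ *$r$-saturated* if $\operatorname{Hom}(N,L)=\operatorname{Hom}(N,L[1])=0$ for all simples $L$ of colour $r$. If $K\subset N$ has no simple quotient of colour $r$, this property passes from $N$ to $N/K$.

**Lemma 3.5.** (a) For $M\in\mathcal A$, the object $\theta_r^2M$ is $r$-saturated. It surjects onto $\theta_rM$ with kernel in $\mathcal A_r$.

(b) If $N$ is $r$-saturated, then $(d(N),e_r)\ge0$. If equality holds, then $\eta_r:T_rN\to N$ is an isomorphism.

*Proof.* (a) Let $L$ have colour $r$, and let $k\le1$. Then $\operatorname{Hom}(\theta_r^2M,L[k])$ injects into $\operatorname{Hom}(T_r^2M,L[k])$, which vanishes by (R1). The map $H^0(\eta_r):\theta_r^2M\to\theta_rM$ has kernel and cokernel in $\mathcal A_r$. The cokernel is zero by Lemma 3.3.

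(b) The map $\theta_rN\to N$ has kernel in $\mathcal A_r$. By saturation it is surjective and splits. Its kernel is then a quotient of $\theta_rN$, hence zero. Now (R2) gives $d(H^{-1}T_rN)=(d(N),e_r)e_r$, and both claims follow. ∎

### 3.3. Heights

Fix any $X\in\mathcal D$ and put
$$U=\{g\in\mathrm{Br}:T_gX\in\mathcal D^{\le0}\},\qquad M_g=H^0(T_gX),\qquad d(g)=d(M_g).$$
If $g\in U$ and $p$ is positive, then $pg\in U$ and $M_{pg}=\theta_pM_g$.

A *cell of type $J$* is a coset $\mathrm{Br}_Jg$ with $J$ spherical and $g\in U$. A *path* is a finite sequence of cells in which consecutive cells are comparable under inclusion.

For spherical $J$, let $\pi_J$ be the projection onto $(\mathbb R^J)^\perp$ along $\mathbb R^J$. The Gram matrix on $\mathbb R^J$ is positive definite, and its inverse has nonnegative entries. This gives two properties.

- **(P1)** $\pi_J$ preserves $\ge$.
- **(P2)** If $(v,e_s)\le0$ for all $s\in J$, then $\pi_Jv\ge v$. If all these pairings are $\ge0$ and one is positive, then $\pi_Jv\le v$ and $\pi_Jv\neq v$.

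The *height* of $C=\mathrm{Br}_Jg$ is $h(C)=\pi_Jd(g)\ge0$. It is well defined by (3.1). The words *lower* and *higher* refer to a fixed lexicographic order on heights, which refines $\le$. Each coordinate takes finitely many values below any bound, so the heights are well ordered.

For $g\in C\cap U$ and $s\in J$,
$$h(\mathrm{Br}_{J\setminus s}\,g)=h(C)+\big(d(g)_s-h(C)_s\big)\,\pi_{J\setminus s}e_s. \tag{3.3}$$
Together with (P1), this gives a third property.

- **(P3)** $C$ contains no lower cell if and only if $d(g)\ge h(C)$ for all $g\in C\cap U$.

Call a cell $C'\subset C$ *critical in $C$* if it contains no lower cell and $(h(C'),e_s)\le0$ for all $s$ in the type of $C$. By (P2), a noncritical subcell is comparable to a lower subcell of $C$. So every subcell is joined to a critical one by a descending path inside $C$.

**Proposition 3.6.** Any two critical cells in $C$ have the same height. They lie in a common subcell of $C$ of that height.

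*Proof.* Let $J$ be the type of $C$. For $i=1,2$, let $C_i$ be critical, of type $J_i$ and height $h_i$. Put
$$Z_i=\{s\in J:(h_i,e_s)=0\}\supset J_i.$$
As $h_i$ is antidominant, $uh_i\ge h_i$ for all $u\in W_J$, and the stabiliser of $h_i$ in $W_J$ is $W_{Z_i}$. We must show that $h_1=h_2$ and $\mathrm{Br}_{Z_1}C_1=\mathrm{Br}_{Z_2}C_2$.

Replace $C_i$ by a minimal subcell of the same height, which is again critical. By (P3) and (3.3),
$$d(g)-h_i\in\sum_{s\in J_i}\mathbb R_{>0}\,e_s\qquad(g\in C_i\cap U). \tag{3.4}$$
By Lemma 3.4 there are $g_0\in C\cap U$ and $q_i\in\mathrm{Br}_J^+$ with $q_ig_0\in C_i$. After deleting initial letters, we may assume $q_i$ has no prefix $\sigma_t$ with $t\in J_i$. Put $M^{(0)}=M_{g_0}$ and $M^{(i)}=\theta_{q_i}M^{(0)}$. Call a subobject of $M^{(i)}$ *admissible* if it lies in $\mathcal A_{J_i}$.

**Step 1.** *In the affine space $h_i+\mathbb R^{J_i}$, the point $h_i$ is interior to*
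$$\Pi_i=\operatorname{conv}\{d(M^{(i)}/K):K\text{ admissible}\}.$$

Let $\xi$ be a nonzero linear form on $\mathbb R^{J_i}$. Choose $u\in W_{J_i}$ such that $\xi\circ u^{-1}$ is nonnegative on each $e_s$, $s\in J_i$. Lemma 3.2(a) and (3.4) give
$$\xi\big(d(M^{(i)}/K_u)-h_i\big)=\xi u^{-1}\big(d(\mathbf uq_ig_0)-h_i\big)>0.$$
The claim follows by convex separation.

We also record an observation. Suppose $M^{(i)}\cong\theta_wN$, where $w$ has no left descent in $J_i$, and let $K$ be admissible. By Lemma 3.2, both $T_w^{-1}K$ and $T_w^{-1}M^{(i)}\cong N/K_w$ lie in $\mathcal A$. The cone $N_K:=T_w^{-1}(M^{(i)}/K)$ lies in $\mathcal D^{\ge0}$. Hence there is an exact sequence in $\mathcal A$:
$$0\to T_w^{-1}K\to N/K_w\to N_K\to0. \tag{3.5}$$

**Step 2.** *Let $q\in\mathrm{Br}_J^+$ be shortest among the elements satisfying the following conditions, which $q_i$ satisfies:*

(i) *$q$ has no prefix $\sigma_t$ with $t\in J_i$;*

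(ii) *$\theta_qM^{(0)}\cong M^{(i)}$;*

(iii) *$qg_0\in\mathrm{Br}_{Z_i}C_i$.*

*Then $q$ is the positive lift of an element $w_i\in W_J$.*

Suppose not. The first non-reduced prefix of a word for $q$ gives a factorisation $q=\mathbf w\sigma_r^2q'$ with $wr>w$. We show that $\bar q=\mathbf w\sigma_rq'$ also satisfies (i)–(iii), contradicting minimality.

By (i), neither $w$ nor $wr$ has a left descent in $J_i$. Use (3.5) with the $r$-saturated object $N=\theta_r^2\theta_{q'}M^{(0)}$. For $L$ simple of colour $r$:

- $\operatorname{Hom}(K_w,L)=0$, because $T_wK_w\in\mathcal A[1]$ and $T_wL\in\mathcal A$.
- $\operatorname{Hom}(T_w^{-1}K,L)=0$, because $T_{wr}^{-1}K\in\mathcal A$ and $T_r^{-1}L\in\mathcal A[-1]$.

So every $N_K$ is $r$-saturated. Let $\gamma=we_r$, a positive root of $W_J$. By Lemma 3.5(b), $(\,\cdot\,,\gamma)\ge0$ on $\Pi_i$. But $(h_i,\gamma)\le0$, and $h_i$ is interior. Hence $(\,\cdot\,,\gamma)$ vanishes on $\Pi_i$, and $\eta_r$ is an isomorphism on every $N_K$.

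*Condition (i).* If $L$ is a composition factor of an admissible subobject, it follows that $\eta_r$ is an isomorphism on $T_w^{-1}L$. So $T_q^{-1}L\cong T_{\bar q}^{-1}L$. Every colour in $J_i$ occurs among these $L$, because $\Pi_i$ has full dimension. Now apply (3.2).

*Condition (ii).* By Lemma 3.5(a), $\theta_r\theta_{q'}M^{(0)}=N/A$ with $A\in\mathcal A_r$. We have $T_rA\in\mathcal A[1]$ and $T_r(N/K_w)\in\mathcal A$. So $\operatorname{Hom}(A,N/K_w)=0$, and thus $A\subset K_w$. Applying $\theta_w$ to $N\twoheadrightarrow N/A\twoheadrightarrow N/K_w$ gives
$$M^{(i)}\twoheadrightarrow\theta_{\bar q}M^{(0)}\twoheadrightarrow M^{(i)}.$$
Both maps are isomorphisms by finite length.

*Condition (iii).* The reflection $wrw^{-1}$ fixes $h_i$, so it lies in $W_{Z_i}$. Write $w=ab$, with $a\in W_{Z_i}$ and $b$ minimal in $W_{Z_i}b$. Then $br=cb$ for some $1\neq c\in W_{Z_i}$. Since $\ell(c)+\ell(b)=\ell(br)$, the element $c$ is simple and $\mathbf b\sigma_r=\sigma_c\mathbf b$. Hence $q\bar q^{-1}=\mathbf a\sigma_c\mathbf a^{-1}\in\mathrm{Br}_{Z_i}$.

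**Step 3.** Put $u=w_2w_1^{-1}$. For admissible $K\subset M^{(1)}$, sequence (3.5) shows that $T_{w_1}^{-1}(M^{(1)}/K)$ is a quotient of $M^{(0)}$. Right exactness of $\theta_{w_2}$ and Lemma 3.2(a) give $d(M^{(2)})\ge u\,d(M^{(1)}/K)$. By Step 1,
$$d(M^{(2)})\ge uh_1\ge h_1. \tag{3.6}$$
Applying $\pi_{J_2}$ gives $h_2\ge\pi_{J_2}h_1\ge h_1$. By symmetry $h_1=h_2=:h$, and so $Z_1=Z_2=:Z$.

By (3.4) and (3.6), $uh-h$ lies in $\mathbb R^{J_2}$, so it is orthogonal to $h$. Since $(uh,uh)=(h,h)$, it has norm zero and therefore vanishes. Thus $u\in W_Z$. Writing $w_1$ and $w_2$ in terms of their common minimal coset representative gives $\mathbf w_2\mathbf w_1^{-1}\in\mathrm{Br}_Z$. By (iii), $\mathrm{Br}_ZC_1=\mathrm{Br}_ZC_2$. ∎

**Proposition 3.7.** If two cells are joined by a path, they are joined by a path on which no cell is higher than both ends.

*Proof.* Choose a path whose greatest height $h$ is least possible, and suppose $h$ is higher than both ends. Consider a segment $D,C_1,\dots,C_k,D'$ in which the $C_l$ have height $h$ and $D,D'$ are lower. It suffices to join $D$ to $D'$ through cells lower than $h$. Let $J_l$ be the type of $C_l$, and put $S_+=\{s\in S:(h,e_s)>0\}$.

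*Case 1: $S_+\neq\varnothing$.* We first show that $J_l\cup S_+$ is spherical. Let $\Gamma$ be a component of its Coxeter graph that meets $S_+$, and let $G$ be the Gram matrix of $\Gamma$. Since $h\ge0$, the vector $G(h|_\Gamma)$ is nonnegative and nonzero. By Perron–Frobenius, the least eigenvalue of $G$ has a strictly positive eigenvector. Taking its dot product with $G(h|_\Gamma)$ shows that this eigenvalue is positive. So $\Gamma$ is spherical. The other components lie in $J_l$.

The cells $C_l^+=\mathrm{Br}_{J_l\cup S_+}C_l$ form a path, and by (P2) they are lower than $h$. If $D\subset C_1$, then $D\subset C_1^+$. If $D\supset C_1$, then by (P2) the type of $D$ contains some $s\in S_+$. In that case $\mathrm{Br}_{J_1\cup\{s\}}C_1$ is lower than $h$ and lies in both $D$ and $C_1^+$. The same argument applies to $D'$.

*Case 2: $S_+=\varnothing$.* By (P2), $D\subset C_1$ and $D'\subset C_k$. Any two lower subcells of one $C_l$ are joined through cells lower than $h$: descend to critical cells and apply Proposition 3.6.

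Now let $C'\subset C$ both have height $h$, and suppose $C$ has a lower subcell. Then $C$ has a critical cell lower than $h$. By Proposition 3.6, $C'$ is not critical in $C$, so $C'$ has a lower subcell too. Starting from $D\subset C_1$, we see that each consecutive pair $C_l,C_{l+1}$ shares a lower subcell. This joins $D$ to $D'$. ∎

### 3.4. Proof of Theorem 3.1

Apply §3.3 to $X[n]$ for $n\ge0$. For large $n$, a word for $g$ gives a path from $\{1\}$ to $\{g\}$ through cells whose types have at most one element.

If $n\ge1$, both ends have height $0$. By Proposition 3.7 we may assume that every cell of the path has height $0$. If $\mathrm{Br}_Jx$ is such a cell, with $x\in U$, then $M_x\in\mathcal A_J$, so $\theta_{w_J}M_x=0$. Hence it is also a cell for $X[n-1]$. By descending induction there is a path for $n=0$, which we now fix as the value of $n$.

(b) By (3.1), every height is $\ge d(X)$, and both ends have height $d(X)\in\mathbb R_{>0}e_\ast$. So there is a path of constant height $d(X)$. If $s$ belongs to the type of one of its cells, then $(e_\ast,e_s)=0$, that is, $s\in I$. Hence $g\in\mathrm{Br}_I$.

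(a) By Lemma 3.4, the intersection of any cell with $U$ is connected in the Cayley graph. So $1$ and $g$ are joined by an edge path inside $U$. By Lemma 3.3, the following claim forces this path to stay in $\mathrm{Br}^+$.

*Claim. If $p\in\mathrm{Br}^+$ does not have prefix $\sigma_s$, then $\theta_pX$ has a simple quotient of colour $s$.*

We induct on length. The case $p=1$ is the hypothesis. Otherwise choose a prefix $\sigma_t$ of $p$. Write $p=p_1p_2$, where $p_1\in\mathrm{Br}^+_{\{s,t\}}$ begins with $\sigma_t$, and neither $\sigma_s$ nor $\sigma_t$ is a prefix of $p_2$. By induction, $\theta_{p_2}X$ has simple quotients $L_s$ and $L_t$ of colours $s$ and $t$.

One of $\theta_{p_1}L_s$ and $\theta_{p_1}L_t$ is nonzero:

- Suppose $m_{st}<\infty$ and both vanish. By (3.2), the lift of $w_{\{s,t\}}$ is a suffix of $p_1$, and hence also a prefix. This contradicts the assumption on $p$.
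- Suppose $m_{st}=\infty$. Collapsing repeated letters by Lemma 3.5(a) gives surjections $\theta_{p_1}L\to\theta_wL$ for some $w\in W_{\{s,t\}}$. One of $s,t$ is not a right descent of $w$, so Lemma 3.2(b) applies.

This nonzero object is a quotient of $\theta_pX$ and lies in $\mathcal A_{\{s,t\}}$. It has no simple quotient of colour $t$, so it has one of colour $s$. ∎

## 4. A reflection action from the Hecke category

Call a realization *generic* if $\Bbbk$ is a field of characteristic $0$ and $a_{st}a_{ts}$ is transcendental over $\mathbb Q$ whenever $m_{st}=\infty$. In this section the realization is generic. It need not be faithful.

For $s\ne t$, the space $V$ is the direct sum of the plane spanned by $\alpha_s,\alpha_t$ and the invariants of $W_{st}=\langle s,t\rangle$. It is reflection faithful for $W_{st}$.

So Soergel's dihedral theorem [So, §4] applies. The indecomposable Soergel bimodules $\mathsf B_u$, for $u\in W_{st}$, have the Kazhdan–Lusztig elements as their classes. If $m_{st}<\infty$, the one for the longest element is
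$$G_{st}=R\otimes_{R^{W_{st}}}R\,(m_{st}).$$

Let $\mathcal I\subset\mathcal H$ be the tensor ideal spanned by maps factoring through objects $XG_{st}Y(j)$, with $X,Y$ Bott–Samelson.

Every braid morphism lies in $\mathcal I$. Indeed, its source is a sum of unshifted $\mathsf B_u$ with $su<u$, and its target is a sum of unshifted $\mathsf B_u$ with $tu<u$. Only $G_{st}$ occurs in both, and degree-zero maps between distinct $\mathsf B_u$ vanish.

**Lemma 4.1.** The objects $R$ and $B_r$, for $r\in S$, are nonzero in $\mathcal H/\mathcal I$.

*Proof.* The polynomial $\alpha_r$ factors through $B_r$. So it suffices to show that any composite of homogeneous maps
$$R\xrightarrow{f}XZ\xrightarrow{g}R,\qquad Z=G_{st}Y,$$
lies in $R_+^2$, where $R_+$ is the ideal generated by $V$.

For an object $M$, split the right $Q$-space $M_Q=M\otimes_RQ$ by the parity of $\ell(x)$. Since $(-1)^{\ell(x)}=\det(x|V)$, every bimodule map preserves this splitting. Let $\operatorname{str}$ be the trace on the even part minus the trace on the odd part.

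Let $X^\vee$ be the Bott–Samelson object of the reversed word. The nested cups and caps satisfy
$$\mathrm{cap}\circ(1_X\otimes\psi)\circ\mathrm{cup}=\operatorname{str}(\psi)\qquad(\psi\in\operatorname{End}X^\vee).$$
To see this, note that an $r$-coloured circle around a polynomial $a$ equals $a-r(a)$. So the two summands of $(B_r)_Q$ have loop values $1$ and $-1$. After localisation, nested cups and caps pair each subexpression only with its reverse. The left side is therefore the signed sum of the diagonal entries of $\psi$.

By biadjointness, $f$ and $g$ correspond to maps $f':X^\vee\to Z$ and $g':Z\to X^\vee$. Thus
$$gf=\operatorname{str}(g'f')=\operatorname{str}(f'g').$$

Put $\Gamma=W_{st}$. Up to shift, $Z=R\otimes_{R^\Gamma}Y$. As $R$ is finite free over $R^\Gamma$, the map $f'g'$ is a sum of maps $a\otimes\phi$. Here $a\in R$, and $\phi$ is an $(R^\Gamma,R)$-bimodule endomorphism of $Y$.

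Split $Y_Q=\bigoplus_\chi Y_\chi$ into eigenspaces for the left action of $R^\Gamma$. Each $\chi$ is the restriction of $x_\chi^{-1}$ for some $x_\chi\in W$, and $\phi$ preserves $Y_\chi$. By Galois theory, $R\otimes_{R^\Gamma}Y_\chi$ is a sum of copies of $Y_\chi$ indexed by $u\in\Gamma$. On the copy indexed by $u$, left multiplication by $a$ is right multiplication by $x_\chi^{-1}u(a)$. Hence
$$\operatorname{str}(a\otimes\phi)=\sum_\chi\det(x_\chi)\;x_\chi^{-1}\Big(\sum_{u\in\Gamma}\det(u)\,u(a)\Big)\operatorname{tr}(\phi|Y_\chi).$$

The inner sum is divisible by $\alpha_s\alpha_t$. Each trace is a sum of eigenvalues of an endomorphism of the finite free right $R$-module $Y$. It is therefore integral over $R$, and it lies in $Q$, so it lies in $R$. Thus $gf\in R_+^2$. ∎

Let $\tilde W$ be the Coxeter group on $S$ with all labels $\infty$. Its elements are the words with no two adjacent letters equal. The module $V$ is also a realization of $\tilde W$; let $\tilde{\mathcal H}$ be its Hecke category.

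Coarsening the decomposition gives a monoidal functor $\tilde{\mathcal H}\to\mathcal H$. The composite $\tilde{\mathcal H}\to\mathcal H/\mathcal I$ is full, by (H1) and because braid morphisms lie in $\mathcal I$.

For $x=s_1s_2\cdots\in\tilde W$, the Kazhdan–Lusztig basis satisfies [Dy]
$$b_sb_x=\begin{cases}(v+v^{-1})b_x&\text{if }s=s_1,\\ b_{sx}+b_{s_1x}&\text{if }s=s_2,\\ b_{sx}&\text{otherwise.}\end{cases} \tag{4.1}$$

A *run* of $x$ is a maximal factor $sts\cdots$ of length at least $2$. The next lemma is essentially in [EL].

**Lemma 4.2.** If each run $sts\cdots$ of $x$ has length at most $m_{st}$, there is an object $P_x\in\tilde{\mathcal H}$ of class $b_x$.

*Proof.* We induct on length. Suppose first that $x$ involves at most two letters $s,t$. The elements $z\le x$ act differently on $V$, so the Bott–Samelson object of $x$ decomposes in $\tilde{\mathcal H}$ as it does in bimodules. Its Kazhdan–Lusztig expansion is the same in $\tilde W$ and in $W_{st}$. By induction, its summand $\mathsf B_x$ has class $b_x$.

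Otherwise write $x=uy$, where $u$ is the first run and ends in $r$. Formula (4.1) and induction on $\ell(u)$ give $b_ub_{ry}=(v+v^{-1})b_x$. So every indecomposable summand of $P_uP_{ry}$ has graded multiplicity divisible by $v+v^{-1}$.

By (H2), the endomorphisms of $P_uP_{ry}$ of degree $\le-2$ form a line, lying in degree $-2$. Hence $P_uP_{ry}\cong P(1)\oplus P(-1)$ for one indecomposable $P$. This $P$ has class $b_x$. ∎

Call $x$ *rigid* if each run $sts\cdots$ has length less than $m_{st}$. The empty word $\varnothing$ is rigid. From now on, view the $P_x$ in $\mathcal H/\mathcal I$. By (H2), formula (4.1) lifts to direct sum decompositions of $B_sP_x$.

If $x$ is rigid and $sx$ is not, then $sx$ begins with a run of length $m_{st}$. By its construction, $P_{sx}=0$.

If $x$ is rigid, then $P_x\neq0$. For length at most $1$ this is Lemma 4.1. In general it follows by induction, since $P_{s_1x}$ is a summand of $B_{s_2}P_x$.

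For rigid $x$ and $y$, fullness and (H2) now give
$$\operatorname{Hom}(P_x,P_y(j))=0\ \ (j<0),\qquad\operatorname{Hom}(P_x,P_y)=\delta_{xy}\Bbbk. \tag{4.2}$$

Consider the additive category of sums of shifts of the $P_x$ with $x$ rigid. Let $\mathcal Q_I$ be its quotient by the objects $P_x(j)$ for which $x$ ends in a letter of $I$. The remaining $P_x$ still satisfy (4.2). By (4.1), Bott–Samelson objects act on $\mathcal Q_I$ from the left. So $\mathcal K$ acts on $\mathcal D_I=K^b(\mathcal Q_I)$.

By (4.2), $\mathcal Q_I$ is an Orlov category. Therefore $\mathcal D_I$ has a bounded t-structure with finite-length heart, whose simples are the nonzero $P_x\langle j\rangle$ [AR, §5].

Colour $P_x\langle j\rangle$ by the first letter of $x$, or by $\ast$ if $x=\varnothing$. Its weight $\lambda(x)$ is the product, over the runs $sts\cdots$ of $x$, of
$$[k]_{st}=\frac{\sin(k\pi/m_{st})}{\sin(\pi/m_{st})},$$
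where $k$ is the length of the run. Here $[k]_{st}=k$ if $m_{st}=\infty$. These weights are at least $1$ and take finitely many values below any bound.

**Proposition 4.3.** The functors $T_s=F_s^{-1}\langle1\rangle\otimes-$ form a reflection action on $\mathcal D_I$.

*Proof.* The braid relations hold by Lemma 2.1. There is a functorial triangle $T_sY\to Y\to B_s(1)Y\to$. By (4.1), its last term involves only words beginning with $s$. This proves (R3).

Suppose $x$ begins with $s$. Then $P_x$ is a summand of some $B_sY$, so the unit map
$$P_x\to B_s(1)P_x\cong P_x\oplus P_x(2)$$
is split injective. Hence $T_sP_x\cong P_x\langle2\rangle[1]$.

Suppose $x$ has colour $a\neq s$. Then $B_sP_x$ is a sum of unshifted $P_y$, so $T_sP_x=[P_x\to B_s(1)P_x]$ lies in the heart. This completes (R1).

For (R2), it remains to show that these $P_y$ have total weight $c_{sa}\lambda(x)$. This is clear for $x=\varnothing$. Otherwise let $k\ge1$ be the length of the longest prefix $asa\cdots$ of $x$, and write $\lambda(x)=[k]_{sa}\,\mu$. By (4.1), the total weight is
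$$\big([k+1]_{sa}+[k-1]_{sa}\big)\mu=c_{sa}\lambda(x).$$
The cases with a missing summand are covered because $[0]_{sa}=0$, and $[m_{sa}]_{sa}=0$ when $m_{sa}<\infty$. ∎

## 5. Proofs of the main results

**Lemma 5.1.** For every realization there is a generic one with the following property. If $E^{i,j'}(F_\alpha,F_\beta)=0$ for all $j'\le j$ in the given realization, then $E^{i,j}(F_\alpha,F_\beta)=0$ in the generic one.

*Proof.* Consider a map of realizations, meaning a ring map and a compatible linear map respecting roots and coroots. It induces a map $R\to R'$. Morphisms of Bott–Samelson objects are the left $R$-linear maps preserving the decompositions, and these decompositions are defined once the roots are inverted. So $R'\otimes_R-$ is a functor. It sends double leaves to double leaves. By (H1), Hom complexes between Rouquier complexes commute with this base change.

Let $k=\operatorname{Frac}\Bbbk$ and $V'=(k\otimes V)\oplus k^S$. Keep the roots, and extend $\alpha_s^\vee$ by the $s$-th coordinate on $k^S$. Passing to $V'$ tensors $E$ with a polynomial ring over $k$ whose variables have degree $2$. This preserves the assumed vanishing.

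The coroots are now linearly independent. Choose coordinates $V'=k^S\oplus k^n$ in which they are the first coordinate functions. The root $\alpha_t$ then has coordinates $a_{st}$ for $s\in S$, and $b_{lt}$ for $1\le l\le n$.

Let $\Lambda$ be the polynomial ring over $\mathbb Z$ in symbols $a_{st}$ (for $s\neq t$) and $b_{lt}$, modulo the relations (2.1). It is free over $\mathbb Z$, because each $\Psi_m$ is monic. Let $\mathfrak m$ be the kernel of the evaluation map $\Lambda\to k$. Choose a minimal prime $\mathfrak p\subset\mathfrak m$, and put $\mathcal O=(\Lambda/\mathfrak p)_{\mathfrak m}$.

This noetherian local domain has characteristic $0$, since minimal primes consist of zero divisors. The symbols that do not occur in (2.1) remain algebraically independent, since minimal primes of a polynomial ring are extended from its coefficient ring.

The same coordinate formulas define roots and coroots over $\mathcal O$. Over $\operatorname{Frac}\mathcal O$, condition (2.1) says that $st$ has order $m_{st}$ whenever this label is finite. So we obtain a realization over $\mathcal O$; in particular, its specialisation $V'$ is a realization. Over $\operatorname{Frac}\mathcal O$ it is generic.

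In each internal degree, the Hom complex is a bounded complex of finite free $\mathcal O$-modules. Ranks of matrices cannot increase under specialisation. So vanishing of cohomology over $k$ implies vanishing over $\operatorname{Frac}\mathcal O$. ∎

**The "only if" parts of Theorem A.** By Lemma 5.1 we may assume that the realization is generic. Let $\iota$ be the automorphism of $\mathrm{Br}$ that inverts every generator. On $\mathcal D_I$, the complex $F_\beta$ acts as $T_{\iota(\beta)}$ up to a twist $\langle k\rangle$. Twists preserve the t-structure and the colours.

*Part 1.* We may take $w$ minimal in $W_Iw$. Put $\gamma=\beta\mathbf w^{-1}$. By Lemma 2.2, $F_\beta$ is an iterated extension of shifts of objects $\Delta_u\Delta_w$ with $u\in W_I$. So $F_\gamma$ is an iterated extension of shifts of the $\Delta_u$.

In $\mathcal D_I$ we have $B_sP_\varnothing=0$ for $s\in I$, so each $\Delta_uP_\varnothing$ is a twist of $P_\varnothing$. Hence all cohomology of $T_{\iota(\gamma)}P_\varnothing$ lies in $\mathcal A_\ast$. By (3.1) it is concentrated in degree $0$. Theorem 3.1(b) gives $\iota(\gamma)\in\mathrm{Br}_I$, so $\beta\in\mathrm{Br}_I\mathbf w$.

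*Part 2.* Work in $\mathcal D_\varnothing$. For each $s\in S$, the hypothesis says that $E^{i,j}(F_\beta^{-1}F_s,\nabla_y)=0$ when $i+j<0$. By Lemma 2.2, $F_\beta^{-1}F_s$ is an iterated extension of objects $\Delta_x\langle j\rangle[n]$ with $n\ge0$.

By Lemma 3.2(b), each $\Delta_xP_\varnothing$ lies in the heart. So $X=\bigoplus_sF_sP_\varnothing$ lies in the heart, and $T_{\iota(\beta^{-1})}X\in\mathcal D^{\le0}$. By (2.2), $X$ has every $P_s$ as a quotient. Theorem 3.1(a) shows that $\iota(\beta^{-1})$ is positive. This braid is $\beta$ read backwards, so $\beta$ is positive. ∎

**Proof of Corollary B.** The hypothesis makes $F_{\alpha\beta^{-1}}$ equivalent to a shift of $R$, possibly without the internal grading. The total space $E$ does not depend on that grading. So Rouquier's formula gives $E(F_{\alpha\beta^{-1}},\nabla_y)=0$ for $y\ne1$. Apply Theorem A(1) with $I=\varnothing$ and $w=1$. ∎

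**Proof of Corollary C.** Let $W'$ be the Coxeter group of $\mathrm{Br}'$. A deleted braid relator of length $2m$ lies in the kernel, and it is nontrivial already in $W'$.

Conversely, take a word of length less than $2m$ that is trivial in $\mathrm{Br}$. Its exponent sum is zero, so it has the form $\alpha\beta^{-1}$, with $\alpha$ and $\beta$ words of length $k<m$.

The geometric realization of $W$ is also a realization of $W'$. By Tits' solution of the word problem in Coxeter groups, $W'\to W$ is injective on elements of length at most $k$. Indeed, no deleted relation can be applied to a word that short. So the two Hecke categories have the same morphisms between Bott–Samelson objects of length at most $k$.

The homotopy equivalence $F_\alpha\simeq F_\beta$ for $W$ is therefore also one for $W'$. By Corollary B, $\alpha=\beta$ in $\mathrm{Br}'$. ∎
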